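# A counterexample to the Gan–Gross–Prasad conjecture for Arthur packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gan, Gross and Prasad conjectured that two representations of Arthur type with a nonzero Bessel functional always lie in the Arthur packets of some relevant pair of parameters. We disprove this over every $p$-adic field, for split special orthogonal groups and for quasi-split unitary groups. Each of our two representations lies in exactly one Arthur packet, and both can be taken in $L$-packets of Arthur type. For orthogonal groups, the Arthur $\mathrm{SL}_2$-types of a distinguished pair can also be arbitrarily far apart.

## 1. Introduction

### 1.1. The problem

Let $F$ be a finite extension of $\mathbb Q_p$. We consider two cases.

- **(O)** $E=F$, $V$ is a quadratic space, and $G(V)=\mathrm{SO}(V)$.
- **(U)** $E/F$ is a quadratic extension, $V$ is a Hermitian space, and $G(V)=\mathrm U(V)$.

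Let $W\subset V$ be nondegenerate, with $W^\perp$ split of odd dimension. For representations $\pi$ of $G(V)$ and $\pi'$ of $G(W)$, let $m(\pi,\pi')$ be the dimension of the space of Bessel functionals [GGP1]. In codimension one it is $\dim\operatorname{Hom}_{G(W)}(\pi\otimes\pi',\mathbb C)$.

We view Arthur parameters as representations of $W_E\times \mathrm{SL}_2\times \mathrm{SL}_2$. The last factor is the Arthur $\mathrm{SL}_2$, and $S_a$ denotes the irreducible $a$-dimensional representation of $\mathrm{SL}_2$. Two parameters are *relevant* if their irreducible summands can be matched by the rule
$$\rho\boxtimes S_a\boxtimes S_b\ \longleftrightarrow\ \rho\boxtimes S_a\boxtimes S_{b\pm1},$$
with only summands having $b=1$ left unmatched [GGP2, §3]. In case (U) one first dualizes one of the parameters; ours will be self-dual.

Arthur packets $\Pi_\psi$ overlap. Put $\Psi(\pi)=\{\psi:\pi\in\Pi_\psi\}$, and say that $\pi$ is *of Arthur type* if this set is nonempty.

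**Conjecture** ([GGP2, Conjecture 7.1]; see also [CCW, Conjecture 1.1(2)]). *If $\pi,\pi'$ are of Arthur type and $m(\pi,\pi')\ne0$, then some pair in $\Psi(\pi)\times\Psi(\pi')$ is relevant.*

### 1.2. Previous results

For $p$-adic general linear groups, relevance is necessary (Gurevich [Gu]) and also sufficient (Chan [Ch]).

For classical groups, Gan, Gross and Prasad showed that a distinguished pair can lie in the packets of a non-relevant pair [GGP2, §7]. This is why the conjecture asks only for *some* relevant pair. They also gave evidence for it from supercuspidal representations.

The strongest results I know are those of Chen, Chong and Wang [CCW], who assume some expected properties of packets for pure inner forms.

- They prove that relevance implies distinction in the associated $L$-packets.
- They prove the conjecture above when both parameters are co-tempered.
- They disprove the necessity direction of [GGP2, Conjecture 6.1]. That statement says that distinction in the $L$-packets attached to $(\psi,\psi')$ forces $(\psi,\psi')$ itself to be relevant.

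As they point out, their basic counterexample satisfies Conjecture 7.1, because one of the representations has a second Arthur parameter. They suggest repairing Conjecture 6.1 by restricting to split forms, or by using Qadri's *strong Ext-relevance* [Q]. The latter also allows $\rho\boxtimes S_a\boxtimes S_b$ to be matched with $\rho\boxtimes S_{b-1}\boxtimes S_a$ or $\rho\boxtimes S_b\boxtimes S_{a+1}$.

### 1.3. The new result

For integers $a>b$ put
$$\mu(a,b)=(S_a\boxtimes S_b)\oplus(S_{a-b+1}\boxtimes S_1)\oplus(S_{a+b-1}\boxtimes S_1),$$
with $W_E$ acting trivially. It has dimension $a(b+2)$.

**Theorem.** *Let $b$ be a positive integer with $b\equiv3\pmod 4$. Assume one of the following.*

- **(O)** *$W\subset V$ are split quadratic spaces whose dimensions have opposite parity. The even dimension is at least $(b+2)^2+3$, and the odd dimension is at least $(b+2)(b+3)+1$.*
- **(U)** *$b=3$, both unitary groups are quasi-split, and $\dim V=\dim W+1\ge30$.*

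*Then there are irreducible representations $\pi$ of $G(V)$ and $\pi'$ of $G(W)$ with the following properties.*

1. *$m(\pi,\pi')=1$.*
2. *Each of $\pi,\pi'$ lies in exactly one Arthur packet. In some order, the two parameters are*
$$\mu(b+2,b)\oplus\vartheta_1\qquad\text{and}\qquad\mu(b+3,b)\oplus\vartheta_2,$$
*where $\vartheta_1,\vartheta_2$ are (possibly empty) sums of nontrivial unitary characters of $W_E$.*
3. *These parameters are neither relevant nor strongly Ext-relevant.*
4. *If $b=3$, then $\pi$ and $\pi'$ lie in the $L$-packets attached to these parameters.*

So the conjecture is false for split $\mathrm{SO}_{n+1}\times\mathrm{SO}_n$ for all $n\ge30$, and for quasi-split $\mathrm U_{n+1}\times \mathrm U_n$ for all $n\ge29$. There are two further consequences.

- The necessity direction of Conjecture 6.1 remains false if one both restricts to split groups and weakens relevance to strong Ext-relevance.
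- For a relevant pair, the partitions defined by the Arthur $\mathrm{SL}_2$ differ by at most $1$ in each part. Our partitions are $(b^{\,b+2},1,\dots,1)$ and $(b^{\,b+3},1,\dots,1)$, and their $(b+3)$-rd parts differ by $b-1$. Hence the conjecture remains false if "$b\pm1$" is replaced by any fixed tolerance.

For split $\mathrm{SO}_{31}\times\mathrm{SO}_{30}$ the parameters are
$$\psi=(S_6\boxtimes S_3)\oplus(S_4\boxtimes S_1)\oplus(S_8\boxtimes S_1),$$
$$\psi'=(S_5\boxtimes S_3)\oplus(S_3\boxtimes S_1)\oplus(S_7\boxtimes S_1)\oplus\chi_1\oplus\chi_2\oplus\chi_1\chi_2\oplus\xi\oplus\xi^{-1}.$$
Here and below, $\chi_1,\chi_2$ are distinct nontrivial quadratic characters, and $\xi$ is an unramified unitary character of $E^\times$ with $\xi^2\ne1$.

### 1.4. The idea

Hazeltine, Kumar and Tung [HKT1, HKT2] study the dual problem, the Adams conjecture, by determining the whole set $\Psi(\pi)$. They draw a summand $S_{2c+1}$ of a tempered parameter in *column* $c$, and cut the parameter into *blocks*. A block is a run of consecutive columns with odd multiplicities and alternating signs. The blocks control both the first occurrence of the theta lift and the set of Arthur parameters. For example, a multiplicity-free block of $b$ integral columns that does not start at $0$ has $2^{b-1}$ Arthur parameters, one for each way of cutting it into intervals.

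We use blocks on the branching side. The Gan–Gross–Prasad root numbers turn two interlaced runs of columns into two blocks, as in the supercuspidal case of [GGP2, §7]. We then induce each block with one segment that spans it. The induced representation is irreducible, so distinction survives. But the block can no longer be cut, and only one Arthur parameter remains.

Relevance now requires one run to be nested in the other. Interlacing also allows one run to be a translate of the other by $\frac12$. This gives the counterexample.

## 2. Notation and quoted results

All classical groups below are quasi-split. We use the endoscopic classification of Arthur [Ar] and Mok [Mok], which also underlies the statement of the conjecture.

For even orthogonal groups we identify representations conjugate under the full orthogonal group, as in [Ar]. This does not affect $m$: an element of $\mathrm O(W)$ of determinant $-1$ preserves the Bessel data and acts on the odd special orthogonal group by an inner automorphism.

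Write $\nu=|\cdot|_E$, and use $\times$ and $\rtimes$ for normalized induction. Let $\Delta[x,y]$ be the unique irreducible subrepresentation of $\nu^x\times\nu^{x-1}\times\dots\times\nu^y$.

Define $\operatorname{Jac}_x\pi$ by requiring $\nu^x\otimes\operatorname{Jac}_x\pi$ to be the $\nu^x$-part of the semisimplified Jacquet module for the Levi subgroup $\mathrm{GL}_1(E)\times G_-$. We use the same notation for general linear groups. For a word $X=(x_1,\dots,x_k)$ put $\operatorname{Jac}_X=\operatorname{Jac}_{x_k}\circ\dots\circ\operatorname{Jac}_{x_1}$. We call $X$ a *word of $\pi$* if $\operatorname{Jac}_X\pi\neq0$.

If $0\ne\pi\hookrightarrow\nu^{x_1}\times\dots\times\nu^{x_k}\rtimes\pi_1$, then $X$ is a word of $\pi$, by Frobenius reciprocity. If moreover $\pi_1$ is irreducible, it occurs in $\operatorname{Jac}_X\pi$. The geometric lemma gives
$$\operatorname{Jac}_z(\Delta[x,y]\rtimes\sigma)=\mathbf 1_{z=x}\,\Delta[x-1,y]\rtimes\sigma+\mathbf 1_{z=-y}\,\Delta[x,y+1]\rtimes\sigma+\Delta[x,y]\rtimes\operatorname{Jac}_z\sigma.\tag{1}$$

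The *columns* of a tempered parameter, or of a member of its packet, are the numbers $c$, with multiplicity, for which $\mathbf 1\boxtimes S_{2c+1}$ is a summand.

The *row* of $S_a\boxtimes S_b$ is $(A,B)=(\frac{a+b}2-1,\frac{a-b}2)$. The restriction of $S_a\boxtimes S_b$ to the diagonal $\mathrm{SL}_2$ has columns $|B|,|B|+1,\dots,A$.

We use the following known results.

**(R1) Langlands classification** [BW, XI.2; Ar; Mok]. An irreducible representation is the unique irreducible subrepresentation of some $\Delta_1\times\dots\times\Delta_t\rtimes\tau$. Here $\tau$ is tempered, and the $\Delta_i$ are essentially square-integrable with negative, weakly increasing exponents. It occurs once in this induced representation, and no other constituent has the same vector of Langlands exponents.

A tempered representation with a repeated column $c$ embeds in $\Delta[c,-c]\rtimes\tau_0$, where $\tau_0$ is tempered and has two fewer copies of $c$. If $\delta$ is a discrete series, then $\xi\times\dots\times\xi\rtimes\delta$ is irreducible.

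**(R2) Infinitesimal characters** [M1; M2, §4; M4]. For a parameter $\phi$, define a representation $\lambda(\phi)$ of $W_E$ by sending $w$ to $\mathrm{diag}(|w|^{1/2},|w|^{-1/2})$ in each $\mathrm{SL}_2$. Put $\lambda(\pi)=\lambda(\phi_\pi)$. A tempered parameter is determined by its $\lambda$.

Every constituent of $\tau\rtimes\sigma$, with $\tau,\sigma$ irreducible, has infinitesimal character $\lambda(\tau)\oplus\lambda(\sigma)\oplus\lambda(\tau)^*$, where $*$ is the conjugate dual. Every $\pi\in\Pi_\psi$ has $\lambda(\pi)=\lambda(\psi)$. (In both (O) and (U), the last statement follows from the preceding one by expanding the characters in (R4) into standard characters.)

**(R3) Discrete series** [X1, Theorem 3.3, §§7–8; M1; M4]. Let $\delta=\pi(\phi,\varepsilon)$ be a discrete series. Assume each summand of $\phi$ is either some $S_k$ or a nontrivial character of $W_E$. Write $\varepsilon(c)$ for the sign of column $c$. Then $\operatorname{Jac}_x\delta=0$ unless $x>0$ is a column and one of the following holds.

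- (a) Either $x\ge1$ and $x-1$ is not a column, or $x=\frac12$ and $\varepsilon(\frac12)=1$. Then $\delta\hookrightarrow\nu^x\rtimes\delta_-$. The discrete series $\delta_-$ is obtained by moving column $x$ to $x-1$ with its sign, or by deleting it if $x=\frac12$.
- (b) $x-1$ is a column and $\varepsilon(x-1)=\varepsilon(x)$. Then $\delta\hookrightarrow\Delta[x,-(x-1)]\rtimes\delta_-$, where $\delta_-$ is obtained by deleting both columns.

If no $x>0$ satisfies (a) or (b), then $\delta$ is supercuspidal.

**(R4) Character identities** [Ar, Theorem 2.2.1; Mok, Theorem 3.2.1]. Let $u_\psi$ be the product of Speh representations of the general linear group attached to $\psi$. There is a stable virtual character $\Theta_\psi$ whose twisted transfer is the twisted character of $u_\psi$. Twisted transfer is injective on stable virtual characters [Ar, Corollary 2.1.2; Mok, §3.1].

Represent an element of the component group $\mathcal S_\psi$ by $s$ with $s^2=1$, and let $\psi=\psi_+\oplus\psi_-$ be the eigenspace decomposition. Then
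$$\Theta_{\psi,s}:=\sum_{\pi\in\Pi_\psi}\langle s_\psi s,\pi\rangle\,\pi$$
is the endoscopic transfer of $\Theta_{\psi_+}\otimes\Theta_{\psi_-}$. Ordinary and twisted transfer are compatible with Jacquet functors [X1, §6 and Appendix C].

The packet $\Pi_\psi$ contains the $L$-packet attached to $\psi$ [Ar, Proposition 7.4.1; Mok, §8.4]. The packet of $\psi\oplus\xi\oplus\xi^{-1}$ consists of the constituents of $\xi\rtimes\pi$ for $\pi\in\Pi_\psi$.

**(R5) Mœglin's construction**, in case (O) [M3; X2, §§7–8; X3, §1]. This is needed only for $b>3$.

Let $\psi$ be of good parity. Suppose it is the sum of $\kappa$, a sum of distinct nontrivial quadratic characters, and of summands with rows $(A_i,B_i)$, where $B_i>0$ and $1\le i\le r$. Order the rows so that $i>j$ whenever $A_i>A_j$ and $B_i>B_j$. Choose integers $T_i\ge0$ so that the intervals $[B_i+T_i,A_i+T_i]$ are disjoint and increasing.

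Let $\delta^+$ be a discrete series in the same Witt tower whose parameter consists of $\kappa$ and the columns of these intervals. Assume its signs alternate within each interval. Apply to $\delta^+$, successively for $i=1,\dots,r$, the Jacquet functor that shifts row $i$ back by $T_i$. The result is zero or a member of $\Pi_\psi$.

The shifting functor is the identity if $T_i=0$. It is $\operatorname{Jac}_{(A_i+T_i,\dots,A_i+1)}$ if $A_i=B_i$. We need only these two cases.

**(R6) Tempered branching** (Waldspurger [W], Beuzart-Plessis [BP]). Let $\phi_1,\phi_2$ be tempered parameters for a quasi-split Bessel pair. In case (O) assume both have trivial determinant. Let $\epsilon(\cdot)$ be the root number, taken in case (U) with an additive character trivial on $F$.

If $\epsilon(\phi_1\otimes\phi_2)=1$, then the quasi-split pair has representations $\sigma_i=\pi(\phi_i,\varepsilon_i)$ with Bessel multiplicity $1$. For columns $c,c+1$ of $\phi_1$, their signs satisfy
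$$\varepsilon_1(c)\varepsilon_1(c+1)=\epsilon\big((S_{2c+1}\oplus S_{2c+3})\otimes\phi_2\big),$$
and symmetrically for $\phi_2$.

**(R7) Standard modules** ([MW, Proposition 1.3] in case (O); [GI, §9] in case (U), codimension one). The Bessel multiplicity of two standard modules, written with positive decreasing exponents, equals that of their tempered classical-group factors. The latter is taken with the larger group first.

## 3. A constraint on Jacquet modules

The argument for the next lemma goes back to Mœglin; compare [X2, Proposition 8.3]. We need it for words that are not monotone.

**Lemma 1.** *Let $\psi=\vartheta\oplus\bigoplus_iS_{a_i}\boxtimes S_{b_i}$, where $\vartheta$ is a sum of nontrivial unitary characters. Let $(A_i,B_i)$ be the rows. Every word of a representation in $\Pi_\psi$ is a shuffle of possibly empty words $X_i$, one for each row, such that:*

1. *a nonempty $X_i$ begins with $B_i$, and does not begin with $(B_i,B_i)$;*
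2. *the letters of $X_i$ lie in $[-A_i,A_i]$, and $A_i$ occurs at most once.*

*Proof.* The words of the Speh representation attached to $S_{a_i}\boxtimes S_{b_i}$ satisfy 1 and 2 by [KL]. By the geometric lemma, the words of a product are exactly the shuffles of words of its factors. The characters in $\vartheta$ contribute no letters. So it suffices to prove
$$\operatorname{Jac}_Xu_\psi=0\quad\Longrightarrow\quad\operatorname{Jac}_X\pi=0\ \text{ for all }\pi\in\Pi_\psi .$$

Take $s$ and $\psi_\pm$ as in (R4). By compatibility with transfer, $\operatorname{Jac}_X\Theta_{\psi,s}$ is a linear combination of transfers of
$$\operatorname{Jac}_{X_+}\Theta_{\psi_+}\otimes\operatorname{Jac}_{X_-}\Theta_{\psi_-},$$
where $X$ is a shuffle of $X_+$ and $X_-$. (In case (U), characters of $\mathrm{GL}_1(E)$ in the endoscopic group are labelled by their images under the $L$-embedding.)

Since $u_\psi=u_{\psi_+}\times u_{\psi_-}$ and $\operatorname{Jac}_Xu_\psi=0$, each such term has $\operatorname{Jac}_{X_e}u_{\psi_e}=0$ for at least one sign $e$. The two-sided Jacquet module of $u_{\psi_e}$ along $X_e$ then vanishes too. Its twisted character is the twisted transfer of $\operatorname{Jac}_{X_e}\Theta_{\psi_e}$. By injectivity, $\operatorname{Jac}_{X_e}\Theta_{\psi_e}=0$.

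Hence $\operatorname{Jac}_X\Theta_{\psi,s}=0$ for all $s$. Fourier inversion on $\mathcal S_\psi$ gives, for every character $\eta$,
$$\sum_{\langle\cdot,\pi\rangle=\eta}\operatorname{Jac}_X\pi=0.$$
All terms are genuine representations, so each is zero. ∎

## 4. A representation with one Arthur parameter

Fix $A,B\in\frac12\mathbb Z$ with $B\ge1$ and $A-B\in\mathbb Z_{\ge2}$. Put $a=A+B+1$ and $b=A-B+1$.

Let $\delta$ be a discrete series with parameter
$$\kappa\oplus S_{2B+1}\oplus S_{2B+3}\oplus\dots\oplus S_{2A+1},$$
whose signs $\varepsilon(B),\dots,\varepsilon(A)$ alternate. Here $\kappa$ is a possibly empty sum of distinct nontrivial quadratic characters, and $\kappa=0$ in case (U). Thus the columns of $\delta$ form one block, which does not start at $0$.

For $k\ge0$ put
$$\sigma=\underbrace{\xi\times\dots\times\xi}_{k}\rtimes\,\delta,\qquad\vartheta=\kappa\oplus(\xi\oplus\xi^{-1})^{\oplus k},\qquad I(\sigma)=\Delta[B,-A]\rtimes\sigma .$$
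By (R1), $\sigma$ is irreducible and tempered.

We call the classical-group factor in the cuspidal support of an irreducible representation its *cuspidal core*. All constituents of $I(\sigma)$ have the same cuspidal core as $\sigma$.

**Lemma 2.**

1. *$\operatorname{Jac}_x\sigma=0$ for $x\ne B$, and $(B,B+1,\dots,A)$ is a word of $\sigma$.*
2. *Let $\tau$ be irreducible and tempered, with columns in $B+\mathbb Z$ and the same cuspidal core as $\sigma$. Then at least $b-1$ distinct columns of $\tau$ have odd multiplicity.*

*Proof.* (1) The functor $\operatorname{Jac}_x$ commutes with $\xi\rtimes-$, so we may take $\sigma=\delta$. The vanishing follows from (R3) and the alternation of signs. Applying (R3a) with $x=B,B+1,\dots,A$ in turn moves the block down by one, and gives the stated word.

(2) Keep moving the block down in this way. If $B$ is an integer, we reach the columns $0,\dots,b-1$. Otherwise we reach $\frac12,\dots,b-\frac12$. In the latter case, if the first sign is $+1$, one more move gives $\frac12,\dots,b-\frac32$ with first sign $-1$. In all cases the final representation is supercuspidal by (R3). So the cuspidal core $\sigma_c$ has at least $b-1$ columns.

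Let $e\in\{0,\frac12\}$ be congruent to $B$ modulo $\mathbb Z$. For a tempered representation with columns in $B+\mathbb Z$, the number of columns is the multiplicity of $\nu^e$ in its infinitesimal character.

Use (R1) to remove pairs of equal columns from $\tau$. This gives a tempered $\tau_0$ with cuspidal core $\sigma_c$, whose columns are the odd-multiplicity columns of $\tau$, each taken once. By (R2), $\lambda(\sigma_c)\subset\lambda(\tau_0)$. Hence $\tau_0$ has at least $b-1$ columns. ∎

For $0\le x\le y$ we have
$$\lambda(\Delta[x,-y])\oplus\lambda(\Delta[x,-y])^*=\lambda(S_{2x+1}\oplus S_{2y+1}).\tag{2}$$
So every constituent of $I(\sigma)$ has the infinitesimal character of $\vartheta\oplus\bigoplus_{c\in C}S_{2c+1}$, where $C$ is the multiset
$$C=\{B,B,B+1,\dots,A-1,A,A\},\qquad|C|=b+2 .$$

The next statement is of the type proved by Muić [Mu]. We give a direct proof covering both (O) and (U).

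**Proposition 3.** *$I(\sigma)$ is irreducible. Hence it is isomorphic to the standard module $\Delta[A,-B]\rtimes\sigma$.*

*Proof.* Let $\pi_1$ be a constituent, with Langlands embedding
$$\pi_1\hookrightarrow\Delta_1\times\dots\times\Delta_t\rtimes\tau.$$
The $\Delta_i$ have negative exponents and $\vartheta$ consists of unitary characters. So (R2) forces $\Delta_i=\Delta[x_i,-y_i]$ with $x_i,y_i\in B+\mathbb Z$ and
$$x_1-y_1\le\dots\le x_t-y_t<0.$$

We claim that every $x_i\ge B$. Suppose $t>0$, and let $j$ be the first index at which $x_j$ is minimal. For $i<j$ we have $x_i>x_j$ and $x_i-y_i\le x_j-y_j$, so $y_i>y_j$. Thus the $j$-th segment is contained in each earlier one, and $\Delta_j$ can be moved to the front. Therefore $\operatorname{Jac}_{x_j}\pi_1\ne0$. By (1) and Lemma 2(1), $x_j\in\{B,A\}$. This proves the claim.

By (2) and (R2), the multiset $C$ is the union of $\{x_1,y_1,\dots,x_t,y_t\}$ and the columns of $\tau$. So $\tau$ has $b+2-2t$ columns. Lemma 2(2) applies to $\tau$ and gives $t\le1$.

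If $t=0$, only $b-2$ columns have odd multiplicity, contradicting Lemma 2(2). So $t=1$ and $\tau$ has $b$ columns. The number of odd-multiplicity columns is at least $b-1$ and is congruent to $b$ modulo $2$. Hence the $b$ columns are distinct, which forces $(x_1,y_1)=(B,A)$.

Thus every constituent of $I(\sigma)$ has the same Langlands exponents as its Langlands subrepresentation. By (R1), $I(\sigma)$ is irreducible. The second assertion follows because the two induced representations have the same semisimplification. ∎

Put $\psi=\mu(a,b)\oplus\vartheta$. Its rows are $(A,B)$, $(B,B)$ and $(A,A)$.

**Proposition 4.** *If $b=3$, then $I(\sigma)$ lies in the $L$-packet attached to $\psi$, and hence in $\Pi_\psi$. In case (O), $I(\sigma)\in\Pi_\psi$ for all $b\ge3$.*

*Proof.* If $b=3$, the $L$-parameter of $\Delta[A,-B]\rtimes\sigma$ is
$$\nu S_a\oplus\nu^{-1}S_a\oplus S_{a-2}\oplus S_a\oplus S_{a+2}\oplus\vartheta .$$
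This is the $L$-parameter attached to $\psi$, so (R4) applies.

Now take any $b\ge3$ in case (O). Since $I(\sigma)\cong\xi\times\dots\times\xi\rtimes I(\delta)$, we may assume $k=0$ by (R4).

Order the rows as $(A,B)<(B,B)<(A,A)$, which is allowed in (R5). Shift them to
$$(A,B),\quad(A+1,A+1),\quad(A+2,A+2).$$
Let $\delta^+$ be obtained from $\delta$ by adding the columns $A+1$ and $A+2$, both with sign $\varepsilon(A)$. The determinant and the product of the signs are unchanged, so $\delta^+$ lies in the same Witt tower. By (R5), $\operatorname{Jac}_X\delta^+$ is zero or a member of $\Pi_\psi$, where
$$X=(A+1,A,\dots,B+1,\ A+2,A+1).$$

Apply (R3b) with $x=A+1$, and then (R3a) with $x=A+2$ and $x=A+1$. This gives
$$\delta^+\hookrightarrow\Delta[A+1,-A]\times\nu^{A+2}\times\nu^{A+1}\rtimes\delta .$$
We also have $\Delta[A+1,-A]\hookrightarrow\nu^{A+1}\times\dots\times\nu^{B+1}\times\Delta[B,-A]$. Since $A>B$, the segment $\Delta[B,-A]$ is not linked to $\nu^{A+2}$ or $\nu^{A+1}$, so it commutes with both. Therefore
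$$\delta^+\hookrightarrow\nu^{A+1}\times\dots\times\nu^{B+1}\times\nu^{A+2}\times\nu^{A+1}\rtimes I(\delta).$$
As $I(\delta)$ is irreducible, it occurs in $\operatorname{Jac}_X\delta^+$. Hence $I(\delta)\in\Pi_\psi$. ∎

**Proposition 5.** *If $I(\sigma)\in\Pi_{\psi_1}$, then $\psi_1=\psi$.*

*Proof.* By (R2), the restriction of $\psi_1$ to the diagonal $\mathrm{SL}_2$ is $\vartheta\oplus\bigoplus_{c\in C}S_{2c+1}$. So $\psi_1$ is the sum of $\vartheta$ and of summands with rows $(A_i,B_i)$, where the intervals $\{|B_i|,\dots,A_i\}$ have multiset union $C$. In particular $B\le|B_i|\le A_i\le A$ for all $i$, and exactly two rows have $A_i=A$.

The following are words of $I(\sigma)$:
$$Y_1=(B,B-1,\dots,-A),$$
$$Y_2=(A,A-1,\dots,-B,\ B,B+1,\dots,A),$$
$$Y_3=(B,B).$$
The word $Y_1$ comes from the definition of $I(\sigma)$. The word $Y_2$ comes from $I(\sigma)\cong\Delta[A,-B]\rtimes\sigma$ and Lemma 2(1). For $Y_3$, formula (1) shows that $\operatorname{Jac}_{(B,B)}I(\sigma)$ contains $\Delta[B-1,-A]\rtimes\operatorname{Jac}_B\sigma\neq0$.

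We apply Lemma 1 to these words.

- The word $Y_2$ begins with $A$, so some row has $B_i=A$. This row is $(A,A)$. Write the other row with $A_i=A$ as $(A,B')$.
- The word $Y_1$ contains $-A$, so a row with $A_i=A$ contributes to it. The first letter of that contribution is $B_i$, and all letters of $Y_1$ are at most $B$. So this row is $(A,B')$, and $B'\le B$.
- The word $Y_2$ contains $A$ twice, so both rows with $A_i=A$ contribute to it. Hence $B'$ is a letter of $Y_2$, and $B'\ge-B$.

Since $|B'|\ge B$, we get $B'=\pm B$. These two rows use all of $C$ except one copy of $B$. So there is exactly one more row, namely $(B,\pm B)$.

Finally, no single row can contribute all of $Y_3$, so two different rows have $B_i=B$. The rows are therefore $(A,A)$, $(A,B)$ and $(B,B)$. ∎

Allowing Arthur parameters with twists $\nu^x$, $0<|x|<\frac12$, adds no further packets, because all exponents of $\lambda(I(\sigma))$ lie in $\frac12\mathbb Z$.

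## 5. Proof of the Theorem

**Step 1: two interlaced runs of columns.** Put $\kappa=\chi_1\oplus\chi_2\oplus\chi_1\chi_2$ in case (O), and $\kappa=0$ in case (U). The characters $\chi_1,\chi_2$ exist because $|F^\times/F^{\times2}|\ge4$. Define
$$\phi_1=S_3\oplus S_5\oplus\dots\oplus S_{2b+1}\oplus\vartheta_1,\qquad\vartheta_1=\kappa\oplus(\xi\oplus\xi^{-1})^{\oplus k_1},$$
$$\phi_2=S_4\oplus S_6\oplus\dots\oplus S_{2b+2}\oplus\vartheta_2,\qquad\vartheta_2=(\xi\oplus\xi^{-1})^{\oplus k_2}.$$

In case (O), $\phi_1$ is orthogonal of even dimension and trivial determinant, and $\phi_2$ is symplectic. In case (U), $\phi_1$ is conjugate-orthogonal of odd dimension, and $\phi_2$ is conjugate-symplectic of even dimension.

By the dimension hypotheses, we can choose $k_1,k_2\ge0$ so that
$$\psi_1=\mu(b+2,b)\oplus\vartheta_1,\qquad\psi_2=\mu(b+3,b)\oplus\vartheta_2$$
are parameters of $G(V)$ and $G(W)$, in some order. Then $\phi_1,\phi_2$ are tempered parameters for a quasi-split Bessel pair in the same two Witt towers.

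**Step 2: root numbers.** For a bounded representation $\rho$ of $W_E$, with inertia invariants $\rho^{I}$, we have
$$\epsilon(\rho\boxtimes S_n)=\epsilon(\rho)^n\det(-\mathrm{Frob}\mid\rho^{I})^{n-1}.$$
In particular $\epsilon(S_n)=-1$ for even $n$. If $m+n$ is odd, then $S_m\otimes S_n$ is a sum of $\min(m,n)$ irreducible representations of even dimension. So
$$\epsilon(S_m\otimes S_n)=(-1)^{\min(m,n)}\qquad(m+n\text{ odd}).\tag{3}$$

The auxiliary characters contribute nothing. Indeed, if $M$ is self-dual with trivial determinant, then
$$\epsilon\big(M\otimes(\xi\oplus\xi^{-1})\big)=\det(M\otimes\xi)(-1)=1 .$$
For even $m$ we also have $\epsilon(\kappa\boxtimes S_m)=(\det\kappa)(-1)^{m/2}=1$. Here we use that a nontrivial unramified quadratic character takes the value $-1$ on Frobenius.

By (3), $\epsilon(\phi_1\otimes\phi_2)=(-1)^N$, where $N$ counts the pairs $n<m$ with $n\in\{3,5,\dots,2b+1\}$ and $m\in\{4,6,\dots,2b+2\}$. Thus $N=b(b+1)/2$, which is even because $b\equiv3\pmod4$.

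By (R6), there are tempered representations $\sigma_i=\pi(\phi_i,\varepsilon_i)$ of the quasi-split pair with Bessel multiplicity $1$.

**Step 3: both runs are blocks.** For $m+n$ odd, the integer $\min(m,n)+\min(m+2,n)$ is odd exactly when $n=m+1$. By (3) and (R6), the signs of $S_m$ and $S_{m+2}$ in one parameter are therefore opposite exactly when $S_{m+1}$ occurs in the other.

This holds for every pair of consecutive columns of $\phi_1$, and for every such pair of $\phi_2$. So both $\sigma_i$ have the form considered in Section 4, with
$$(A,B)=(b,1)\ \text{ for }\sigma_1,\qquad(A,B)=\left(b+\tfrac12,\tfrac32\right)\ \text{ for }\sigma_2 .$$
The corresponding values of $a$ are $b+2$ and $b+3$.

**Step 4: conclusion.** Let $\pi,\pi'$ be $I(\sigma_1),I(\sigma_2)$, ordered so that $\pi$ is a representation of $G(V)$.

By Proposition 3, both are irreducible standard modules. By (R7), $m(\pi,\pi')$ equals the multiplicity of $(\sigma_1,\sigma_2)$, which is $1$. This proves (1).

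Propositions 4 and 5 give $\Psi(I(\sigma_i))=\{\psi_i\}$, and for $b=3$ they place $I(\sigma_i)$ in the $L$-packet attached to $\psi_i$. This proves (2) and (4).

For (3), consider the summand $S_{b+2}\boxtimes S_b$ of $\psi_1$. Since $b>1$, it must be matched. Under relevance or strong Ext-relevance, its partner would be one of
$$S_{b+2}\boxtimes S_{b-1},\qquad S_{b+2}\boxtimes S_{b+1},\qquad S_{b-1}\boxtimes S_{b+2},\qquad S_b\boxtimes S_{b+3}.$$
Since $b\ge3$, the Arthur $\mathrm{SL}_2$ acts nontrivially on all four. The only summand of $\psi_2$ on which it acts nontrivially is $S_{b+3}\boxtimes S_b$, which is not in the list. This proves (3). ∎

**Remark.** The parameters $\psi_1,\psi_2$ become relevant when the two copies of $\mathrm{SL}_2$ are exchanged in both. So a corrected matching rule would have to allow $S_a\boxtimes S_b\leftrightarrow S_{a+1}\boxtimes S_b$ in some situations. We do not determine such a rule, and we make no claim about archimedean fields or Fourier–Jacobi models.

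## References

- [Ar] J. Arthur, *The endoscopic classification of representations*, AMS Colloq. Publ. 61 (2013).
- [BP] R. Beuzart-Plessis, Endoscopie et conjecture locale raffinée de Gan–Gross–Prasad pour les groupes unitaires, *Compos. Math.* 151 (2015).
- [BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS (2000).
- [CCW] R. Chen, J. Q. Chong, C. Wang, Non-tempered Gan–Gross–Prasad conjecture for classical groups: the Bessel case, arXiv:2611.20494.
- [Ch] K. Y. Chan, Restriction for general linear groups: the local non-tempered Gan–Gross–Prasad conjecture (non-Archimedean case), *J. reine angew. Math.* 783 (2022).
- [GGP1] W. T. Gan, B. H. Gross, D. Prasad, Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups, *Astérisque* 346 (2012).
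- [GGP2] W. T. Gan, B. H. Gross, D. Prasad, Branching laws for classical groups: the non-tempered case, *Compos. Math.* 156 (2020).
- [GI] W. T. Gan, A. Ichino, The Gross–Prasad conjecture and local theta correspondence, *Invent. Math.* 206 (2016).
- [Gu] M. Gurevich, On restriction of unitarizable representations of general linear groups and the non-generic local Gan–Gross–Prasad conjecture, *J. Eur. Math. Soc.* 24 (2022).
- [HKT1] A. Hazeltine, A. Kumar, A. Tung, Beyond the Adams conjecture, arXiv:2607.23885.
- [HKT2] A. Hazeltine, A. Kumar, A. Tung, On Arthur packets containing a fixed tempered representation, arXiv:2602.13090.
- [KL] A. Kret, E. Lapid, Jacquet modules of ladder representations, *C. R. Math.* 350 (2012).
- [M1] C. Mœglin, Classification et changement de base pour les séries discrètes des groupes unitaires $p$-adiques, *Pacific J. Math.* 233 (2007).
- [M2] C. Mœglin, Comparaison des paramètres de Langlands et des exposants à l'intérieur d'un paquet de Langlands, *J. Lie Theory* 19 (2009).
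- [M3] C. Mœglin, Multiplicité 1 dans les paquets d'Arthur aux places $p$-adiques, *Clay Math. Proc.* 13 (2011).
- [M4] C. Mœglin, Paquets stables des séries discrètes accessibles par endoscopie tordue; leur paramètre de Langlands, *Contemp. Math.* 614 (2014).
- [MW] C. Mœglin, J.-L. Waldspurger, La conjecture locale de Gross–Prasad pour les groupes spéciaux orthogonaux: le cas général, *Astérisque* 347 (2012).
- [Mok] C. P. Mok, Endoscopic classification of representations of quasi-split unitary groups, *Mem. AMS* 235 (2015).
- [Mu] G. Muić, Composition series of generalized principal series; the case of strongly positive discrete series, *Israel J. Math.* 140 (2004).
- [Q] M. S. Qadri, Non-tempered Ext branching laws for the $p$-adic general linear group, *Int. Math. Res. Not.* (2025).
- [W] J.-L. Waldspurger, La conjecture locale de Gross–Prasad pour les représentations tempérées des groupes spéciaux orthogonaux, *Astérisque* 347 (2012).
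- [X1] B. Xu, On the cuspidal support of discrete series for $p$-adic quasisplit $Sp(N)$ and $SO(N)$, *Manuscripta Math.* 154 (2017).
- [X2] B. Xu, On Mœglin's parametrization of Arthur packets for $p$-adic quasisplit $Sp(N)$ and $SO(N)$, *Canad. J. Math.* 69 (2017).
- [X3] B. Xu, A combinatorial solution to Mœglin's parametrization of Arthur packets for $p$-adic quasisplit $Sp(N)$ and $O(N)$, *J. Inst. Math. Jussieu* 20 (2021).
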